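\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\begin{document}

\title[Discontinuous Monge-Amp\`ere potentials]{Discontinuous solutions to degenerate complex Monge-Amp\`ere equations and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complex Monge-Amp\`ere equations in a semipositive and big class have bounded solutions, and it is a long-standing question whether these are continuous.

We show that the answer is negative in every dimension $n\ge5$, even for an integral class on a projective manifold, a real analytic reference form and a real analytic positive density. In these examples continuous approximation of quasi-plurisubharmonic functions and the global viscosity comparison principles fail, and the Monge-Amp\`ere flow with smooth initial datum has no continuous solution for large times. We also construct nef and big line bundles which carry a bounded plurisubharmonic metric but no continuous one.
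\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a resolution of singularities, the K\"ahler-Einstein equation \cite{EGZ09} and the K\"ahler-Ricci flow \cite{ST17} of a singular variety lead to equations of the type
\begin{equation}\label{MA}
(\theta+dd^c\f)^n=e^{\al\f}\mu
\end{equation}
and
\begin{equation}\label{MAF}
(\theta+dd^c\phi_t)^n=e^{\partial_t\phi+\al\phi}\mu,
\end{equation}
on a compact K\"ahler manifold $X$ of dimension $n$, where
\begin{itemize}
\item $\theta$ is a smooth closed $(1,1)$-form which is semipositive and big, that is, $\theta\ge0$ and $\int_X\theta^n>0$;
\item $\al\ge0$ is a constant;
\item $\mu$ is a measure with density in $L^{1+\e}$, of mass $\int_X\theta^n$ if $\al=0$.
\end{itemize}

When $\theta$ is K\"ahler, the solution of \eqref{MA} is continuous by Ko\l odziej's theorem \cite{Kol98}. In general it is bounded \cite{EGZ09,DP10,BEGZ10} and locally H\"older continuous on the ample locus \cite{DDGHKZ14}. Whether it is continuous on all of $X$ has been a basic question since the theory began. It is proved in \cite{EGZ09} under the hypothesis that every $\theta$-plurisubharmonic ($\theta$-psh) function is a decreasing limit of continuous ones. The general case is recorded as open in \cite{DZ10}, and Eyssidieux, Guedj and Zeriahi have asked whether the solution is even H\"older continuous \cite[\S3.2]{DGZ16}.

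Global continuity was a main goal of the viscosity approach. It was stated for \eqref{MA} in \cite{EGZ11}, continuous approximation was deduced from it in \cite{EGZ15}, and the parabolic counterparts are Theorems A and B of \cite{EGZ14}. The argument of \cite{EGZ11} was later found not to give continuity at the singularities, see \cite{EGZ17} and the introduction of \cite{GGZ23}. Other methods apply when $\theta$ is the pull-back of a K\"ahler form on a normal space. After \cite{DZ10,CGZ13,GGZ23}, this case was settled by Cho and Choi \cite{CC24}. Their proof uses the strict positivity of the form downstairs.

In this article we show that continuity fails in general. The obstruction is that continuous potentials may be unable to distinguish two points which bounded potentials do distinguish.

\medskip
\noindent{\bf Theorem A.}
{\em For every $n\ge5$ there exist a projective manifold $X$ of dimension $n$, a line bundle $L$ on $X$, a real analytic semipositive and big form $\theta\in c_1(L)$, and points $p,q\in X$ such that
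\begin{enumerate}
\item $v(p)=v(q)$ for every continuous $\theta$-psh function $v$;
\item $u(p)<u(q)$ for some bounded $\theta$-psh function $u$.
\end{enumerate}
In particular $u$ is not a pointwise limit of continuous $\theta$-psh functions.}
\medskip

The {\it first section} provides a way to prescribe a subvariety along which a semipositive and big form degenerates. In the {\it second section} we choose this subvariety so that it contains an infinite chain of curves on which $\theta$ vanishes. A continuous potential is constant on the closure of the chain, and this gives (1).

The function $u$ is built in the {\it third section}. It is obtained by truncating a function with logarithmic poles along the chain. For such a function to be finite at a limit point of the chain, the strength of its poles must decay. We arrange that the chain passes infinitely often through a correspondence of smaller dimension, and we show that the strength can be divided by $4$ at each passage.

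The {\it fourth section} contains the applications. The first one answers the question above.

\medskip
\noindent{\bf Theorem B.}
{\em Let $(X,\theta)$ be as in Theorem A and fix $\al\ge0$. There is a real analytic positive volume form $\mu$ on $X$ for which the bounded solution of \eqref{MA} is discontinuous. There is also a smooth function on $X$ whose $\theta$-psh envelope is discontinuous.}
\medskip

Discontinuous local solutions of complex Monge-Amp\`ere equations are known, see for instance \cite{WW26}. In Theorem B the manifold is compact and all the data are real analytic. We next turn to flows.

\medskip
\noindent{\bf Theorem C.}
{\em Fix $\al>0$ and let $(X,\theta,\mu)$ be as in Theorem B. For all sufficiently large $T$:
\begin{enumerate}
\item the flow \eqref{MAF} with $\phi_0=0$ has no continuous viscosity solution on $[0,T[\times X$;
\item it has a bounded subsolution $\underline\phi$ and a bounded supersolution $\overline\phi$, both uniformly Lipschitz in $t$, with $\underline\phi_0\le0\le\overline\phi_0$ and $\sup(\underline\phi-\overline\phi)>0$.
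\end{enumerate}
The viscosity comparison principle also fails for \eqref{MA}.}
\medskip

Thus Theorems A and B of \cite{EGZ14}, as stated in the preprint of July 2014, need a further hypothesis on the class. The applications to K\"ahler-Einstein metrics and to the K\"ahler-Ricci flow on log terminal varieties are not affected, since continuity holds there by \cite{CC24}.

If we do not ask for a smooth semipositive representative, the phenomenon can be made stronger.

\medskip
\noindent{\bf Theorem D.}
{\em For every $n\ge5$ there is a nef and big line bundle on a projective manifold of dimension $n$ which admits a metric with bounded psh local weights, but no continuous metric with psh local weights.}
\medskip

In such a class no current with minimal singularities has continuous potentials, so the solutions constructed in \cite{BEGZ10} are discontinuous for \emph{every} smooth positive density.

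Several ingredients of the construction are classical. Flat bundles of infinite order on an elliptic curve underlie Zariski's example of a nef and big bundle which is not semi-ample, whose metrics were studied by Koike \cite{Koi15}. The use of projective bundles to make a class big goes back to Cutkosky \cite{Cut86}. Infinite equivalence relations created by gluing components are familiar from \cite[Chapter 9]{Kollar13}. Our patching of potentials by maxima follows Richberg \cite{Ric68}.

\section{Geometric background}

We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Manifolds are connected. The letter $C$ denotes a positive constant which may change from line to line.

\subsection{Semipositive forms degenerating along a given subvariety}

\begin{prop}\label{ambient}
Let $M$ be a projective manifold with a fixed Riemannian distance, $Z\subset M$ a nonempty closed algebraic subset, $\omega$ a K\"ahler form on $M$, and $m\ge1$. There exist a projective bundle $\pi:X\to M$ of arbitrarily large dimension, a divisor $H\subset X$, a proper real analytic function $\rho:W\to[0,+\infty[$ on $W:=X\setminus H$, and $\delta\in\,]0,1/2]$ such that:
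\begin{enumerate}
\item $dd^c\log(1+\rho)$ extends to a real analytic semipositive form $\Theta\in c_1(\mathcal O_X(H))$, which is positive on $\{\rho>0\}$;
\item $\{\rho=0\}$ is the image of an algebraic section of $\pi$ over $Z$;
\item $\log\rho$ is psh, $dd^c\log\rho^\delta\ge\pi^*\omega$, and $\dist(\pi(\cdot),Z)\le C\rho^{m\delta}$ on $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a very ample hermitian line bundle $B$ and a section $g$ of some $B^{\oplus J}$ with zero set $Z$. By the \L ojasiewicz inequality, $\dist(\cdot,Z)^N\le C|g|^2$ for some $N\ge2$. Set $\delta=1/(mN)$. Let $A$ be a power of $B$ with a Fubini-Study metric of curvature $\omega_A\ge\omega/\delta$. Since $A\otimes B$ is globally generated, there is a surjection $Q:(A^{-1})^{\oplus J'}\to B^{\oplus J}$ for every large $J'>J$. The kernel $\mathcal E$ of
$$
\mathcal O_M\oplus(A^{-1})^{\oplus J'}\longrightarrow B^{\oplus J},\qquad (w_0,w)\longmapsto Qw-w_0g,
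$$
is a vector bundle. Let $X$ be the bundle of lines in $\mathcal E$ and $H=\{w_0=0\}$. Then $W$ is the affine bundle $\{Qw=g\}$, and we put $\rho=|w|^2$. The zero vector belongs to $W$ exactly over $Z$, which gives (2).

Locally $\rho=e^{\phi_A}\sum|w_i|^2$ with $dd^c\phi_A=\omega_A$, so $dd^c\log\rho\ge\pi^*\omega_A$. Moreover $|g|^2\le C\rho$ on $W$. This gives (3).

The metric induced on $\mathcal O_X(1)=\mathcal O_X(H)$ is real analytic and gives the section $w_0$ the squared norm $(1+\rho)^{-1}$. Its curvature $\Theta$ therefore extends $dd^c\log(1+\rho)$. By convexity of $t\mapsto\log(1+e^t)$ we have $\Theta\ge\frac{\rho}{1+\rho}\pi^*\omega_A$ on $W$, and $\Theta$ is positive along the fibers of $\pi$. This proves (1).
\end{proof}

We shall identify $Z$ with $\{\rho=0\}$ and omit $\pi^*$ from the notation. Note that $\Theta$ restricts to zero on every submanifold of $Z$.

\subsection{Lowering the dimension}

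\begin{defi}
Let $\theta$ be a smooth closed real $(1,1)$-form on a projective manifold and $Z'$ a closed algebraic subset. We write $\mathcal P(Z',\theta)$ for the set of continuous functions $Z'\to\R$ whose restriction to every compact complex submanifold contained in $Z'$ is $\theta$-psh.
\end{defi}

\begin{lem}\label{cut}
Let $X$ be a projective manifold, $Z'\subset X$ a closed algebraic subset of dimension at most $4$, $O\subset X$ a nonempty open set, and $5\le n\le\dim X$. There exist a projective manifold $Y$ of dimension $n$ and a morphism $\nu:Y\to X$, birational onto its image, such that:
\begin{enumerate}
\item $\nu(Y)$ contains $Z'$ and meets $O$;
\item for any smooth closed real $(1,1)$-form $\theta$ on $X$, every continuous $\nu^*\theta$-psh function on $Y$ has the form $v\circ\nu$ with $v|_{Z'}\in\mathcal P(Z',\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Add a point of $O$ to $Z'$. Let $Y_0$ be the intersection of $\dim X-n$ general hypersurfaces of large degree containing $Z'$. By Bertini's theorem it has pure dimension $n$ and is smooth outside $Z'$. At a given smooth point of $Z'$, the differentials of the equations are general elements of a conormal space of dimension at least $\dim X-4$, so they are independent. Hence $Y_0$ is smooth at the generic point of each component of $Z'$, and its singular set has dimension at most $3\le n-2$. Being a complete intersection of ample divisors, $Y_0$ is therefore normal and connected. Let $\nu:Y\to Y_0$ be a projective resolution.

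The fibers of $\nu$ are compact and connected. By the maximum principle, a continuous $\nu^*\theta$-psh function is constant on them, so it descends to a continuous function $v$ on $Y_0$. If $\Sigma\subset Z'$ is a compact submanifold, choose a projective manifold mapping to $\nu^{-1}(\Sigma)$ and onto $\Sigma$. Using local sections of this map, we see that $v$ is $\theta$-psh on a dense Zariski open subset of $\Sigma$. By continuity it is $\theta$-psh on $\Sigma$.
\end{proof}

\section{A constraint on continuous potentials}

\subsection{A ruled surface}

Fix $\gamma\in SO(2,\R)$ of infinite order and let it act on $\PP^1$ as a M\"obius transformation. It preserves the Fubini-Study form and the smooth function
$$
h(\zeta)=\frac{\operatorname{Im}\zeta}{1+|\zeta|^2},
$$
and its orbits in the circle $\R\cup\{\infty\}$ are dense. Let $S$ be the quotient of $\C\times\PP^1$ by
$$
(t,\zeta)\mapsto(t+1,\gamma\zeta),\qquad (t,\zeta)\mapsto(t+i,\zeta).
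$$
This is the projectivization of a flat unitary bundle on an elliptic curve, hence a projective surface. The function $h$ descends to $S$, and the Fubini-Study form descends to a real analytic semipositive form $\omega_S\in c_1(\mathcal O_S(1))$.

Let $F\subset S$ be the fiber over $t=0$, identified with $\C\cup\{\infty\}$. On the part $S^\circ$ of $S$ lying over $\{|t|<1/2\}$, the coordinate $\zeta$ defines a holomorphic retraction $S^\circ\to F$ which pulls back the Fubini-Study form to $\omega_S$.

\begin{lem}\label{circle}
A continuous $\omega_S$-psh function $v$ on $S$ is constant on $\R\subset F$.
\end{lem}

\begin{proof}
For fixed $\zeta$, the function $t\mapsto v(t,\zeta)$ is bounded and subharmonic on $\C$, hence constant. Thus $v|_F$ is invariant under $\gamma$.
\end{proof}

\subsection{Four correspondences}

Set $M=S^2\times S^2\times S\times\PP^1$. We write its points as $(x,x',s,c)$, with $x=(y,z)$ and $x'=(y',z')$. Let $\theta_M$ be the sum of the five pull-backs of $\omega_S$. It vanishes in the direction of $c$.

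For $1\le i\le4$, let $R_i$ be the closure in $F^5$ of the set of $(x,x',s)\in\C^5$ which satisfy
\begin{equation}\label{quadric}
y'^2+z^2+s^2=2
\end{equation}
and the condition $(\Gamma_i)$ below:
\begin{align*}
(\Gamma_1)&\quad x'=x, & (\Gamma_2)&\quad x'=(2y,z/2),\\
(\Gamma_3)&\quad y=1,\ \ x'=(z/2,1), & (\Gamma_4)&\quad x=(0,0),\ \ x'=(-1,-1).
\end{align*}
The condition $(\Gamma_i)$ holds on all of $R_i$, with $2\cdot\infty=\infty$. The union $R$ of the $R_i$ has dimension $2$.

Observe that \emph{$R_3$ is disjoint from $R_1\cup R_2\cup R_4$}. Indeed on $R_3$ we have $y=z'=1$ and $y'=z/2$. Condition $(\Gamma_1)$ would force $y'=z=1$, condition $(\Gamma_2)$ would force $y'=z=2$, and $(\Gamma_4)$ requires $y=0$.

The purpose of \eqref{quadric} is to restrict the domain of these correspondences on real points. To quantify this, consider the smooth function
$$
I=h(y')^2+h(z)^2+h(s)^2\qquad\text{on }S^5.
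$$

\begin{lem}\label{gap}
There is $\eta>0$ such that, at every point of $R$ where $I<2\eta$, the number $\max(|y'|,|z|)$ is either less than $3/2$ or greater than $3$.
\end{lem}

\begin{proof}
On the compact subset of $R$ where $3/2\le\max(|y'|,|z|)\le3$, the coordinate $s$ is finite and \eqref{quadric} holds. Since $9/4>2$, the numbers $y',z,s$ cannot all be real there, so $I$ does not vanish.
\end{proof}

We now define
$$
Z=\big(F^2\times S^2\times S\times\{0\}\big)\ \cup\ \big(S^2\times F^2\times S\times\{\infty\}\big)\ \cup\ \big(R\times\PP^1\big)\subset M.
$$
Let $Z'\subset Z$ be the union of $R\times\PP^1$ and the images of the six maps $R\times S\to M$ which send $((y,z,y',z',s),\xi)$ to
\begin{equation}\label{six}
\begin{array}{lll}
(y,z,\xi,z',s,0),&(y,z,0,\xi,s,0),&(y,z,0,0,\xi,0),\\[2pt]
(\xi,z,y',z',s,\infty),&(0,\xi,y',z',s,\infty),&(0,0,y',z',\xi,\infty).
\end{array}
\end{equation}
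Then $\dim Z'\le4$. Since $R_1$ projects onto $F^2$, the set $Z'$ contains the points $(y,z,0,0,0,0)$ and $(0,0,y,z,0,\infty)$ for all $y,z\in F$. We set
$$
p=(1,1,0,0,0,0),\qquad q=(-1,-1,0,0,0,0).
$$

\subsection{The infinite chain}

\begin{prop}\label{chain}
Every $v\in\mathcal P(Z',\theta_M)$ satisfies $v(p)=v(q)$.
\end{prop}

\begin{proof}
Put $v_0(y,z)=v(y,z,0,0,0,0)$ and $v_\infty(y,z)=v(0,0,y,z,0,\infty)$. Let $(x,x',s)\in R\cap\R^5$. The function $v$ is subharmonic, hence constant, on $\{(x,x',s)\}\times\PP^1$. Applying Lemma \ref{circle} to the six copies of $S$ in \eqref{six}, we obtain
$$
v_0(x)=v(x,x',s,0)=v(x,x',s,\infty)=v_\infty(x').
$$
When $x,x'\in[-1,1]^2$, equation \eqref{quadric} has a real solution $s$. So $v_0(x)=v_\infty(x')$ for any two points of this square which satisfy one of the $(\Gamma_i)$.

By $(\Gamma_1)$, $v_0=v_\infty$ on the square. By $(\Gamma_2)$, for integers $j,l\ge0$ the value $v_0(2^{-j},2^{-l})$ depends only on $j+l$. By $(\Gamma_3)$, $v_0(1,2^{-k})=v_0(2^{-k-1},1)$ for all $k\ge0$. All these values therefore equal $v_0(1,1)$, and continuity yields $v_0(1,1)=v_0(0,0)$. Finally $(\Gamma_4)$ gives $v_0(0,0)=v_0(-1,-1)$.
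\end{proof}

\section{Construction of a discontinuous potential}

\subsection{A model function}

Let $\lambda(t)=\chi_1(t)\log t$, where $\chi_1$ is smooth and non-increasing, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,+\infty[$. Set $\lambda(0)=-\infty$ and $\lambda(+\infty)=0$. Then $\lambda\le0$ is non-decreasing, and
\begin{equation}\label{four}
\lambda(t^4)\le4\lambda(t)\qquad\text{for all }t\ge0.
\end{equation}
Indeed the right side vanishes if $t\ge1/4$, and otherwise $\lambda(t^4)=4\log t\le4\lambda(t)$.

For $x=(y,z)\in F^2$, real numbers $a,b\ge0$ and integers $j,l\ge0$ with sum $k=j+l$, we set
$$
\Phi_{j,l}(x;a,b)=\max\Big\{4^{-k}\lambda\big(|2^jy-1|+2^ka\big),\ 4^{-k-1}\lambda\big(|2^lz-1|+2^kb\big)\Big\}
$$
and
$$
\Phi(x;a,b)=\sum_{j,l\ge0}\Phi_{j,l}(x;a,b)\in[-\infty,0].
$$
The discs $D_j=\{|2^j\zeta-1|<1/4\}$ have pairwise disjoint closures, contained in $\{|\zeta|\le5/4\}$. The term $\Phi_{j,l}$ vanishes unless $x\in D_j\times D_l$ and $a,b<1/4$. In particular at most one term of the sum is nonzero. The function $\Phi$ is non-decreasing in $a$ and $b$, and finite if $a>0$.

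For $a=b=0$ the function $\Phi$ has a pole at each point $(2^{-j},2^{-l})$ of the chain and vanishes at the origin. The parameters $a,b$ will be used to extend it away from $Z$. The next three lemmas record its behavior under perturbation, its invariance and its positivity.

\begin{lem}\label{shift}
There is $C_0>0$ such that, for $x=(y,z)$ and $\tilde x$ in $F^2$, $a,b\ge0$, and $\e\ge C_0\dist(x,\tilde x)$:
\begin{enumerate}
\item $\Phi(x;a,b)\le\Phi(\tilde x;a+\e,b+\e)$;
\item if $z=1$, then $\Phi(x;a,0)\le\Phi(\tilde x;a+\e,0)$.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases we may assume that the right side is nonzero. Then $\e<1/4$ and $\tilde x=(\tilde y,\tilde z)\in D_j\times D_l$ for some $j,l$. If $C_0$ is large, it follows that $|y-\tilde y|\le\e$ and $|z-\tilde z|\le\e$. Since $\Phi\le\Phi_{j,l}$, with equality at $\tilde x$, it suffices to prove the inequalities for $\Phi_{j,l}$. Now (1) is the triangle inequality. In (2) we have $\tilde z\in D_0$, so $l=0$. The second entry of $\Phi_{j,0}(x;a,0)$ is then $-\infty$, and only the first entries need to be compared.
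\end{proof}

\begin{lem}\label{invariance}
Let $(x,x',s)\in R$ satisfy $I<2\eta$, and let $a\ge0$.
\begin{enumerate}
\item If $(x,x',s)\notin R_3$, then $\Phi(x;a,a)=\Phi(x';a,a)$.
\item If $(x,x',s)\in R_3$, then $\Phi(x;a,a)=\Phi(x';a/2,b)$ for all $0\le b\le a^4/2$.
\end{enumerate}
\end{lem}

\begin{proof}
There is nothing to prove on $R_1$, and both sides vanish on $R_4$. On $R_2\cup R_3$, if $\max(|y'|,|z|)>3$, then each of $x,x'$ has a coordinate of modulus greater than $3/2$, and again both sides vanish. By Lemma \ref{gap} we may thus assume that $|y'|,|z|<3/2$.

On $R_2$ this gives $|y|,|z'|<3/4$, so $y,z'\notin D_0$. The remaining terms match, because $\Phi_{j+1,l}(x;a,a)=\Phi_{j,l+1}(x';a,a)$ for all $j,l\ge0$.

On $R_3$ we have $y=z'=1$ and $|y'|<3/4$. Only the terms $\Phi_{0,l}$ can contribute at $x$, and only the terms $\Phi_{l+1,0}$ at $x'$, with $l\ge0$. Set
$$
G_l=4^{-l-1}\lambda\big(|2^lz-1|+2^la\big)\ge4^{-l-1}\lambda(2^la).
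$$
Then
\begin{align*}
\Phi_{0,l}(x;a,a)&=\max\{4^{-l}\lambda(2^la),\,G_l\}=G_l,\\
\Phi_{l+1,0}(x';a/2,b)&=\max\{G_l,\,4^{-l-2}\lambda(2^{l+1}b)\}=G_l.
\end{align*}
The first line uses $\lambda\le0$. The second uses $2^{l+1}b\le(2^la)^4$ and \eqref{four}.
\end{proof}

Let $\omega_{F^2}$ be the product Fubini-Study form on $F^2$.

\begin{lem}\label{psh}
There is $C_1>0$ with the following property. Let $x$ be a holomorphic map from a complex manifold to $F^2$, and let $a,b\ge0$ be continuous functions on this manifold with $\log a$ and $\log b$ psh. Then $\Phi(x;a,b)+C_1(a^2+b^2)$ is $C_1x^*\omega_{F^2}$-psh.
\end{lem}

\begin{proof}
The function $\ell(t)=\lambda(e^t)$ is non-decreasing and $\ell''$ has compact support, so $\ell''(t)\ge-Ce^{2t}$. For $(\xi,\xi')\in\R^2$ put $E=e^\xi+e^{\xi'}$. Since $\log E$ is convex, the Hessian of $\ell(\log E)$ is at least
$$
-C(dE)^2\ge-2C\big(e^{2\xi}d\xi^2+e^{2\xi'}d\xi'^2\big).
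$$
Hence $\lambda(e^\xi+e^{\xi'})+C(e^{2\xi}+e^{2\xi'})$ is convex, and it is non-decreasing in each variable.

On $x^{-1}(\C^2)$, substitute $\xi=\log|2^jy-1|$ and $\xi'=\log(2^ka)$, and divide by $4^k$. As $j\le k$, we find that
$$
4^{-k}\lambda\big(|2^jy-1|+2^ka\big)+C(|y|^2+a^2)
$$
is psh. The second entry of $\Phi_{j,l}$ is treated in the same way. Therefore $\Phi_{j,l}+P$ is psh, where $P=C(|y|^2+|z|^2+a^2+b^2)$ does not depend on $j,l$.

A finite sum of distinct $\Phi_{j,l}$ coincides locally with one of them. So $\Phi+P$ is a decreasing limit of psh functions, finite where $a>0$, and it is psh on $x^{-1}(\C^2)$. It remains to note that $\Phi=0$ where $\max(|y|,|z|)>5/4$, and that $dd^c(|y|^2+|z|^2)\le25\,\omega_{F^2}$ where $\max(|y|,|z|)<2$.
\end{proof}

\subsection{Gluing}\label{gluing}

Choose a section of a hermitian vector bundle on $M$, holomorphic and with zero set $R_3\times\PP^1$, and let $\tau\le1$ be its norm. The function $\tau$ is Lipschitz and $\log\tau$ is quasi-psh. Since $R\setminus R_3$ is compact, we can fix $\Lambda\ge12$ with
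\begin{equation}\label{Lambda}
\tau\ge12/\Lambda\qquad\text{on }(R\setminus R_3)\times\PP^1.
\end{equation}
Set $\kappa=(1+|c|^2)^{-1/2}$ and $\kappa'=|c|(1+|c|^2)^{-1/2}$. Fix a K\"ahler form $\omega$ on $M$ such that $\log\kappa$, $\log\kappa'$ and $\log(\kappa'\tau)$ are $\omega$-psh.

We apply Proposition \ref{ambient} to $(M,Z,\omega)$ with $m=4$. This provides $X,W,\rho,\delta$ and $\Theta$. The form
$$
\theta=\theta_M+\Theta
$$
is real analytic and semipositive, it is positive on $\{\rho>0\}$, and it represents $c_1(L)$ for a line bundle $L$ on $X$.

For a large constant $K$, still to be chosen, we define on $W$
$$
\sigma=K\rho^\delta,\qquad r=\sigma\kappa,\qquad r'=\sigma\kappa'.
$$
The functions $\log r$, $\log r'$ and $\log(r'\tau)$ are psh. We work on the open set
$$
\Omega=\{\sigma<\Lambda,\ I<\eta\}\subset W,
$$
where
\begin{equation}\label{close}
d:=\dist(\pi(\cdot),Z)\le CK^{-4}\sigma^4\le CK^{-4}\Lambda^4,
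\end{equation}
with $C$ independent of $K$.

Points of $Z$ with $c\ne\infty$ have $x\in F^2$, and points of $Z$ with $c\ne0$ have $x'\in F^2$. Hence, for $K$ large, $x\in(S^\circ)^2$ on $\Omega\cap\{|c|<\Lambda\}$ and $x'\in(S^\circ)^2$ on $\Omega\cap\{|c|>1/\Lambda\}$. Let $\hat x,\hat x'\in F^2$ be their images under the retraction. We set
\begin{align*}
U&=\Phi(\hat x;r,r)&&\text{on }\Omega\cap\{|c|<\Lambda\},\\
U'&=\Phi(\hat x';r',r'\tau)&&\text{on }\Omega\cap\{|c|>1/\Lambda\}.
\end{align*}

\begin{prop}\label{glue}
If $K$ is large enough, then
$$
U\le U'\ \text{ on }\Omega\cap\{\Lambda/2<|c|<\Lambda\},\qquad
U'\le U\ \text{ on }\Omega\cap\{1/\Lambda<|c|<2/\Lambda\}.
$$
\end{prop}

\begin{proof}
Consider a point of $\Omega$ with $1/\Lambda<|c|<\Lambda$. Let $(\tilde x,\tilde x',\tilde s,\tilde c)\in Z$ be a point nearest to its projection, and let $\tilde\tau$ be the value of $\tau$ there. By \eqref{close}, for $K$ large we have $\tilde c\notin\{0,\infty\}$, so $(\tilde x,\tilde x',\tilde s)\in R$, and $I<2\eta$ at this point. Lemma \ref{invariance} applies to it.

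Put $\e=C_2d$, where $C_2$ is independent of $K$ and so large that
$$
\e\ge\max\big\{C_0\dist(\hat x,\tilde x),\ C_0\dist(\hat x',\tilde x'),\ |\tau-\tilde\tau|\big\}.
$$
Since $\sigma\le2\Lambda r$, estimate \eqref{close} gives $\e\le CK^{-4}r^4$. Also $r,r'<\Lambda$. We can therefore choose $K$, independently of the point, so that
\begin{equation}\label{small}
\e\le r/12,\qquad \e\le6/\Lambda,\qquad(\Lambda+1)\e\le r^4/32.
\end{equation}

\smallskip
\noindent{\bf Case 1:} $|c|>\Lambda/2$. Here $r'\ge\Lambda r/2\ge6r$. By Lemma \ref{shift}(1), $U\le\Phi(\tilde x;2r,2r)$.

If $(\tilde x,\tilde x',\tilde s)\notin R_3$, then $\tau\ge6/\Lambda$ by \eqref{Lambda} and \eqref{small}, so $r'\tau\ge3r$. Lemmas \ref{invariance}(1) and \ref{shift}(1) give
$$
U\le\Phi(\tilde x';2r,2r)\le\Phi(\hat x';3r,3r)\le U'.
$$
If $(\tilde x,\tilde x',\tilde s)\in R_3$, the second coordinate of $\tilde x'$ is $1$. Lemmas \ref{invariance}(2) and \ref{shift}(2) give
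$$
U\le\Phi(\tilde x';r,0)\le\Phi(\hat x';2r,0)\le U'.
$$

\smallskip
\noindent{\bf Case 2:} $|c|<2/\Lambda$. Here $r'\le r/6$, so $r'+\e\le r/4$. By Lemma \ref{shift}(1),
\begin{equation}\label{back}
U'\le\Phi(\tilde x';r/4,r'\tau+\e).
\end{equation}
If $(\tilde x,\tilde x',\tilde s)\notin R_3$, the right side is at most $\Phi(\tilde x';r/2,r/2)=\Phi(\tilde x;r/2,r/2)$. If $(\tilde x,\tilde x',\tilde s)\in R_3$, then $\tau\le\e$, so
$$
r'\tau+\e\le(\Lambda+1)\e\le\tfrac12(r/2)^4,
$$
and the right side of \eqref{back} equals $\Phi(\tilde x;r/2,r/2)$ by Lemma \ref{invariance}(2). In both situations
$$
U'\le\Phi(\tilde x;r/2,r/2)\le\Phi(\hat x;r/2+\e,r/2+\e)\le U.
$$
This completes the proof.
\end{proof}

\subsection{The global potential}

\begin{theo}\label{potential}
There is a bounded $\theta$-psh function $u$ on $X$ which is H\"older continuous near $p$ and $q$ and satisfies $u(p)<u(q)$.
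\end{theo}

\begin{proof}
Fix $K$ as in Proposition \ref{glue}. On $\Omega$ set
$$
\widehat U=\begin{cases}U&\text{if }|c|\le1/\Lambda,\\ \max(U,U')&\text{if }1/\Lambda<|c|<\Lambda,\\ U'&\text{if }|c|\ge\Lambda.\end{cases}
$$
By the proposition, $\widehat U$ coincides near each point with $U$, $U'$ or $\max(U,U')$. Let
$$
\Psi=r^2+r'^2+(r'\tau)^2=\sigma^2(1+\kappa'^2\tau^2).
$$
Then $\log\Psi$ is psh on $W$, and $\Psi\le2\sigma^2$. The pull-backs of $\omega_{F^2}$ by $\hat x$ and $\hat x'$ are bounded by $\theta_M$, so Lemma \ref{psh} shows that $\widehat U+2C_1\Psi$ is $C_1\theta_M$-psh on $\Omega$. Moreover $\widehat U\le0$, with equality where $\sigma\ge\Lambda/2$: there $r\ge1/4$ on the domain of $U$, and $r'\ge1/4$ on the domain of $U'$.

Let $\chi$ be a smooth function of $I$ with values in $[0,1]$, equal to $1$ for $I$ near $0$ and to $0$ for $I\ge\eta/2$. On the universal cover of $M$, both $\chi$ and $\theta_M$ are pulled back from the product $(\PP^1)^5$ of the fibers of the five ruled surfaces, and $\theta_M$ comes from a K\"ahler form there. Hence $dd^c\chi\le C\theta_M$. The function
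$$
V=\max(\widehat U,-\chi)
$$
vanishes outside the compact subset $\{\sigma\le\Lambda/2,\ I\le\eta/2\}$ of $\Omega$. We extend it by $0$ to $W$. Then $V+C_3\Psi$ is $C_3\theta_M$-psh on $W$ for some $C_3>1$.

Set $C_4=C_3(1+2\Lambda^2)^2$. Where $\sigma<\Lambda$, the function $C_4\log(1+\Psi)-C_3\Psi$ is a convex non-decreasing function of $\log\Psi$, hence psh. Where $\sigma>\Lambda/2$ we have $V=0$. It follows that $V/C_4+\log(1+\Psi)$ is $\theta_M$-psh on $W$, so
$$
u=\max\Big\{\frac{V}{C_4}+\log\frac{1+\Psi}{1+\rho},\ -1\Big\}
$$
is $\theta$-psh on $W$. It is bounded because $\Psi\le2K^2\rho^{2\delta}$ and $2\delta\le1$. It therefore extends across $H$ to a bounded $\theta$-psh function on $X$.

At $p$ and $q$ we have $c=0$ and $\rho=\Psi=I=0$. Since $U$ is upper semicontinuous and $U(p)=\Phi((1,1);0,0)=-\infty$, we have $V=-1$ near $p$. Near $q$ the point $\hat x$ is close to $(-1,-1)$, so $V=0$. Thus $u(p)=-1/C_4$ and $u(q)=0$. Finally $\Psi$ is locally H\"older continuous, hence so is $u$ near these two points.
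\end{proof}

\begin{proof}[Proof of Theorem A]
Choose $X$ above of dimension at least $n$. Apply Lemma \ref{cut} to $Z'\subset X$ and $O=\{\rho>0\}$. The form $\nu^*\theta\in c_1(\nu^*L)$ is real analytic, semipositive, and positive somewhere, hence big. Choose preimages of $p$ and $q$ in $Y$. Since $\mathcal P(Z',\theta)=\mathcal P(Z',\theta_M)$, Proposition \ref{chain} shows that every continuous $\nu^*\theta$-psh function takes the same value at these two points. The bounded $\nu^*\theta$-psh function $u\circ\nu$ does not. So $(Y,\nu^*L,\nu^*\theta)$ has the required properties.
\end{proof}

\section{Applications}

In the first two subsections, $(X,\theta,p,q,u)$ is as in Theorem A and $dV$ is a real analytic positive volume form on $X$.

\subsection{Elliptic equations and envelopes}

Monge-Amp\`ere measures of bounded potentials are taken in the sense of \cite{BT82}. We use three known facts about a semipositive and big form $\theta\in c_1(L)$.
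\begin{itemize}
\item[(E)] Let $0\le f\in L^\infty(X)$ have positive integral, equal to $\int_X\theta^n$ if $\al=0$. Then \eqref{MA} with $\mu=f\,dV$ has a bounded $\theta$-psh solution. It is unique if $\al>0$, and unique up to a constant if $\al=0$. See \cite{EGZ09,BEGZ10,GZ17}.
\item[(S)] For $\al=0$, if such densities $f_j$ are uniformly bounded and converge to $f$ in $L^1$, then the solutions with supremum $0$ converge uniformly to the one for $f$. See \cite[Theorem C]{GZ12}.
\item[(P)] For $g$ smooth, the envelope $P_\theta(g)=\sup\{v\text{ $\theta$-psh},\ v\le g\}$ has a Monge-Amp\`ere measure with bounded density. See \cite{Ber09}.
\end{itemize}

\begin{proof}[Proof of Theorem B]
Let $g_j$ be smooth functions decreasing to $u$. Then $u\le P_\theta(g_j)\le g_j$. For $j$ large, the function $\psi=P_\theta(g_j)$ thus satisfies $\psi(p)<\psi(q)$, and it is discontinuous by Theorem A.

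By (P), $(\theta+dd^c\psi)^n=e^{\al\psi}f\,dV$ with $f$ bounded. Real analytic functions are dense in $C^0(X)$ by the Stone-Weierstrass theorem. So we can choose positive, uniformly bounded, real analytic functions $f_j$ converging to $f$ almost everywhere and having the same integral as $f$. Let $\f_j$ solve \eqref{MA} with $\mu=f_j\,dV$, and put $m_j=\sup\f_j$. If $\al=0$ we normalize by $m_j=\sup\psi$, and (S) shows that $\f_j\to\psi$ uniformly.

If $\al>0$, we pass to a subsequence so that $\f_j-m_j$ converges almost everywhere to a $\theta$-psh function. The identity
$$
e^{\al m_j}\int_Xe^{\al(\f_j-m_j)}f_j\,dV=\int_X\theta^n
$$
and dominated convergence show that $m_j$ has a finite limit. The densities $e^{\al\f_j}f_j$ are then uniformly bounded and converge in $L^1$. By (S), $\f_j$ converges uniformly to a bounded solution of \eqref{MA} with $\mu=f\,dV$. By (E) this solution is $\psi$.

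In both cases $\f_j(p)<\f_j(q)$ for some $j$, so $\f_j$ is discontinuous.
\end{proof}

\subsection{Monge-Amp\`ere flows}

We recall the viscosity notions of \cite{CIL92,EGZ11,EGZ14} for $\mu>0$. For a real $(1,1)$-form $\beta$, let $\beta_+^n$ equal $\beta^n$ where $\beta\ge0$, and $0$ elsewhere. An upper semicontinuous function is a subsolution of \eqref{MAF} if
$$
(\theta+dd^c\xi)_+^n\ge e^{\partial_t\xi+\al\xi}\mu
$$
at every point with $t>0$ where a $C^{1,2}$ function $\xi$ touches it from above. Omitting the subscript $+$ gives the same notion, as one sees by adding nonnegative hermitian forms to $\xi$. A lower semicontinuous function is a supersolution if the reverse inequality holds for functions touching it from below. A solution is a continuous function which is both. The definitions for \eqref{MA} are analogous.

\begin{proof}[Proof of Theorem C]
Let $\f$ be the discontinuous solution of \eqref{MA}, let $\f_*$ be its lower semicontinuous regularization, and set $J=\max_X(\f-\f_*)>0$. By Kodaira's lemma there are a K\"ahler form $\omega$, a divisor $D$, and a function $\varrho$ which is smooth outside $D$, tends to $-\infty$ along $D$, and satisfies $\theta+dd^c\varrho\ge\omega$.

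For $0<\e\le1$ let $\f_\e$ be the smooth solution \cite{Aub78,Yau78} of
$$
(\theta+\e\omega+dd^c\f_\e)^n=e^{\al\f_\e}\mu,\qquad\theta+\e\omega+dd^c\f_\e>0.
$$
By the pluripotential comparison principle, $\f_\e\ge\f$, and $\f_\e$ decreases as $\e$ decreases. The limit is a bounded solution of \eqref{MA}, so it equals $\f$. Fix $A$ with $|\f_\e|\le A$ for all $\e$. We prove the theorem for every $T$ such that $2Ae^{-\al T}<J$.

\smallskip
\noindent{\bf Step 1:} {\it the comparison principles fail.}
The functions $\f_\e\pm Ae^{-\al t}$ are classical solutions of \eqref{MAF} with $\theta$ replaced by $\theta+\e\omega$. The upper and lower relaxed limits of $\f_\e$ are $\f$ and $\f_*$. By stability of viscosity inequalities \cite[\S6]{CIL92},
$$
\underline\phi=\f-Ae^{-\al t},\qquad\overline\phi=\f_*+Ae^{-\al t}
$$
are a subsolution and a supersolution of \eqref{MAF}. They satisfy $\underline\phi_0\le0\le\overline\phi_0$, while $\max_X(\underline\phi_t-\overline\phi_t)=J-2Ae^{-\al t}$ is positive for $t$ close to $T$. For the same reason $\f$ is a subsolution of \eqref{MA} and $\f_*$ is a supersolution, although $\f\not\le\f_*$.

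\smallskip
\noindent{\bf Step 2:} {\it there is no solution.}
Suppose $\phi$ is a solution on $[0,T[\times X$ with $\phi_0=0$. Fix $T'<T$ and $b>0$. If
$$
\phi-\f_\e-Ae^{-\al t}-\frac{b}{T'-t}
$$
were positive somewhere on $[0,T'[\times X$, it would have a positive maximum at a point with $t>0$. The corresponding test function $\xi$ satisfies $\partial_t\xi+\al\xi>\al\f_\e$ and $(\theta+dd^c\xi)^n_+\le e^{\al\f_\e}\mu$, a contradiction. Letting $b\to0$, $T'\to T$ and $\e\to0$ gives $\phi\le\f+Ae^{-\al t}$.

For the lower bound we use Tsuji's device \cite{Tsu88}. Normalize $\varrho\le-A$ and set
$$
w_\e=\frac{\f_\e+\e\varrho}{1+\e}-\frac n\al\log(1+\e).
$$
Since $\varrho\le\f_\e$, we have $w_\e\le A$ and, outside $D$,
$$
(\theta+dd^cw_\e)_+^n\ge(1+\e)^{-n}e^{\al\f_\e}\mu\ge e^{\al w_\e}\mu.
$$
A positive maximum of $w_\e-Ae^{-\al t}-b/(T'-t)-\phi$ would be attained outside $D$ at a positive time, and would contradict the supersolution inequality. Hence $\phi\ge\f-Ae^{-\al t}$ outside $D$. This extends to $X$, because $\phi_t$ is continuous and the value of $\f$ at any point is its upper limit along $X\setminus D$.

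We have shown that $|\phi_t-\f|\le Ae^{-\al t}$ on $X$. As $\phi_t$ is continuous, $J\le2Ae^{-\al t}$ for all $t<T$. This contradicts the choice of $T$.
\end{proof}

\subsection{Line bundles with no continuous psh metric}

We attach to $X$ a curve through $p$ and $q$ along which every potential is forced to take different values at these points.

\begin{proof}[Proof of Theorem D]
Let $(X,L,\theta)$ be as in \S\ref{gluing} and $u$ as in Theorem \ref{potential}. We equip $L$ with a metric of curvature $\theta$.

\smallskip
\noindent{\bf Step 1:} {\it attaching a curve.}
Let $\Sigma\subset X$ be a smooth complete intersection curve through $p$ and $q$. Then $L\cdot\Sigma>0$. We replace $(L,\theta,u)$ by a large multiple, which does not affect the conclusion of Proposition \ref{chain}. We can then find sections $f_0,\dots,f_N$ of $L|_\Sigma$ such that $f_1,\dots,f_N$ generate $L|_\Sigma(-p-q)$ and $\log|f_0|^2=u$ at $p$ and at $q$. The morphism $f=[f_0:\dots:f_N]$ takes the value $o=[1:0:\dots:0]$ exactly at $p$ and $q$, and it is immersive there. Let $\Sigma_1$ be its graph, and set
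$$
M_1=X\times\PP^N,\qquad\theta_1=\theta-\omega_{FS},
$$
$$
Z_1=(X\times\{o\})\cup\Sigma_1,\qquad Z_1'=(Z'\times\{o\})\cup\Sigma_1.
$$
With $|f|^2=\sum|f_i|^2$, we have $\theta_1+dd^c\log|f|^2=0$ on $\Sigma_1$.

We claim that
\begin{equation}\label{empty}
\mathcal P(Z_1',\theta_1)=\emptyset.
\end{equation}
Indeed, for $v$ in this set, $v-\log|f|^2$ would be constant on $\Sigma_1$. Then $v(p,o)-v(q,o)=u(p)-u(q)\ne0$, which contradicts Proposition \ref{chain}.

\smallskip
\noindent{\bf Step 2:} {\it local extensions.}
Let $\bar u$ be the function on $Z_1$ equal to $u$ on $X\times\{o\}$ and to $\log|f|^2$ on $\Sigma_1$. Near $X\times\{o\}$ and off $\Sigma_1$, it has the bounded $\theta_1$-psh extension $u+\log(1+|b|^2)$, where $b$ is the affine coordinate of $\PP^N$ centered at $o$.

Near each point of $\Sigma_1$ it has a H\"older continuous $\theta_1$-psh extension. To see this at $(p,o)$ or $(q,o)$, choose coordinates $(\xi,b)$ in which $X\times\{o\}=\{b=0\}$ and $\Sigma_1$ is the $b_1$-axis. Let $\phi$ be a smooth local potential of $\theta_1$, and set $g=\phi+\bar u$ on $Z_1$. Then
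$$
g(\xi,0)+g(0,(b_1,0,\dots,0))-g(0,0)-\phi
$$
is such an extension. At the other points of $\Sigma_1$, pull back $\phi+\bar u$ by a local holomorphic retraction onto $\Sigma_1$ and subtract $\phi$.

We obtain finitely many open sets $B_i\subset M_1$ covering $Z_1$, and bounded $\theta_1$-psh functions $u_i$ on $B_i$ which equal $\bar u$ on $Z_1\cap B_i$. We take the charts centered on $\Sigma_1$ so small that they meet $X\times\{o\}$ only where $u$ is H\"older continuous. Then, for $i\ne j$, both $u_i$ and $u_j$ are H\"older continuous near each point of $Z_1\cap B_i\cap B_j$. Choose $\chi_i\in C_c^\infty(B_i,[0,1])$ with $\max_i\chi_i=1$ near $Z_1$. By compactness there is $m\ge1$ such that
$$
|u_i-u_j|\le C\dist(\cdot,Z_1)^{2/m}\qquad\text{on }\supp\chi_i\cap\supp\chi_j.
$$

\smallskip
\noindent{\bf Step 3:} {\it a bounded global potential.}
Apply Proposition \ref{ambient} to $(M_1,Z_1)$, with this $m$ and a K\"ahler form $\omega_1$ for which all the $\chi_i$ are $\omega_1$-psh. Denote the result by $X_1,W_1,\rho_1,\delta_1,\Theta_1$, and put $\sigma_1=\rho_1^{\delta_1}$. The functions $\sigma_1e^{\chi_i}$ are psh, and $|u_i-u_j|\le C\sigma_1^2$ over $\supp\chi_i\cap\supp\chi_j$. For a small constant $a>0$, define on $\{\rho_1<3a\}$
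$$
G=\max_i\,\big(u_i+\sigma_1e^{\chi_i}\big),
$$
where at each point we use the indices $i$ such that the point lies over $\supp\chi_i$.

If $a$ is small, at each point some $\chi_j$ equals $1$. Any term with $\chi_i\le1/2$ can then be discarded, since
$$
u_i+\sigma_1e^{\chi_i}\le u_j+C\sigma_1^2+\sigma_1e^{1/2}\le u_j+\sigma_1e.
$$
Near a given point, $G$ is therefore the maximum over the fixed set of indices for which $\chi_i>0$ at that point. So $G$ is bounded and $\theta_1$-psh.

For a large integer $k$, the function $k\log(\rho_1/a)$ is $\theta_1$-psh on $W_1$ and exceeds $G$ on $\{2a<\rho_1<3a\}$. Thus $\max\{G,k\log(\rho_1/a)\}$ extends by $k\log(\rho_1/a)$ to a $\theta_1$-psh function on $W_1$. Subtracting $k\log(1+\rho_1)$, we get a bounded $(\theta_1+k\Theta_1)$-psh function, which extends to $X_1$.

\smallskip
\noindent{\bf Step 4:} {\it conclusion.}
The form $\theta_2=\theta_1+(k+1)\Theta_1$ represents $c_1(L_2)$ for a line bundle $L_2$ on $X_1$. Let $\nu:Y\to X_1$ be given by Lemma \ref{cut} for $Z_1'$ and $O=\{\rho_1>0\}$. By Step 3, the class of $\nu^*(\theta_1+k\Theta_1)$ has a bounded psh potential, so it is nef. The form $\nu^*\Theta_1$ is semipositive and big. Hence $\nu^*L_2$ is nef and big and has a metric with bounded psh weights. A continuous psh metric on $\nu^*L_2$ would give an element of $\mathcal P(Z_1',\theta_2)=\mathcal P(Z_1',\theta_1)$, contradicting \eqref{empty}.
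\end{proof}

\section{Concluding remarks: the role of semi-ampleness}

Suppose $\theta$ is the pull-back of a K\"ahler form under a resolution of a normal space. A curve on which $\theta$ vanishes then lies in a fiber. The fibers are closed and every potential is constant on them, so a chain of such curves forces the same equalities on bounded and on continuous potentials. This agrees with the continuity theorem of \cite{CC24}. In Theorem A the equivalence relation generated by the closures of these curves is not closed, and $L$ is not semi-ample. The existence of the contraction in \cite{CC24} therefore cannot be replaced by semipositivity of the form, however regular that form is.

The bound $n\ge5$ comes from the equality $\dim Z'=4$: two dimensions carry the correspondences and two more the ruled surface. Our construction does not reach dimensions $2\le n\le4$, and it would be interesting to determine the smallest dimension in which discontinuous solutions occur.

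\end{document}
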